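# Bootstrap inference for the Wasserstein distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plug-in estimators of the squared Wasserstein distance between $s$-smooth densities on the $d$-dimensional torus are known to permit root-$n$ inference when $s>(d-4)/2$. With less smoothness their bias dominates. We treat the Fourier coefficients of the densities as incidental parameters and let the bootstrap reproduce this bias. An iterated bootstrap gives efficient inference as soon as $s$ exceeds $\max_{j\ge2}\{d/(2j)-2/(j-1)\}$, and no estimator is uniformly root-$n$ consistent below this threshold. This holds for all $d\geq5$ when one density is known and for $d\ge 11$ when both are unknown. We also find the minimax exponent below the threshold, for all $s>0$ in the first case and all $s\ge1$ in the second.

**JEL Classification:** C14, C15

**Keywords:** bootstrap, incidental parameter problem, minimax rate, optimal transport, Wasserstein distance

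## Introduction

The squared Wasserstein distance between two distributions is hard to estimate from $n$ observations in dimension $d\ge5$. The distance between the empirical distributions has a bias that can be of order $n^{-2/d}$ (Chizat et al. 2020). Without restrictions on the distributions, no estimator improves on this rate by more than a logarithmic factor (Manole and Niles-Weed 2024). A central limit theorem holds around the estimator's expectation (del Barrio and Loubes 2019), but it does not deliver confidence intervals for the distance itself.

The usual remedy is to assume densities with $s$ derivatives and to plug in density estimators. The strongest result we know of is due to Manole, Balakrishnan, Niles-Weed and Wasserman (2024). They obtain the rate $n^{-1/2}+n^{-2(1+s)/(d+2s)}$, and an efficient, correctly centered normal limit when $s>(d-4)/2$.[^1] To our knowledge it has remained open how much smoothness root-$n$ inference requires, and what rate is attainable when there is less.

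This paper answers both questions on the torus. When one density is known, the minimax risk is $n^{-r+o(1)}$, where

$$
r=\min\{1/2,\rho\},\qquad \rho=\min_{j\ge2}\rho_j,\qquad \rho_j=\frac{2+js}{2s+d(1-1/j)} .
$$

The same is true when both densities are unknown and $s\ge1$. Efficient inference is possible when $\rho>1/2$, that is, when $s$ exceeds

$$
s_*(d)=\max_{j\ge2}\Big\{\frac d{2j}-\frac2{j-1}\Big\}.
$$

For $d\ge12$ this equals $(d-8)/4$, less than half of what was needed before. For $d=5$ it equals $1/36$, against $1/2$. In contrast to integral functionals of a density (Bickel and Ritov 1988; Birgé and Massart 1995), the threshold is not always set by the quadratic term of the functional. Terms of every order can bind.

Our first theorem uses an observation of Higgins and Jochmans (2022). In panel models with many fixed effects, refitting on data simulated from the fitted model reproduces the incidental-parameter bias, so that this bias never has to be derived. Here the incidental parameters are Fourier coefficients. Their procedure, applied without change, already lowers the requirement to $s>3(d-4)/8$. To reach $s_*(d)$ we iterate the bootstrap on a truncated expansion of the distance.[^2] The main technical ingredient is a bound on derivatives of all orders of the Wasserstein distance, which we obtain by solving the Monge–Ampère equation for complex densities.

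Section 1 describes the setting and the plug-in estimator. Section 2 gives the two bootstrap procedures. Section 3 contains examples and Section 4 comments on computation. Section 5 states the assumptions and theorems. The conclusion lists what remains open, and all proofs are in the appendix.

[^1]: See also Deb, Ghosal and Sen (2021) and Vacher et al. (2021). Hundrieser et al. (2024) give centered limit laws for the empirical distance when $d\le3$, and del Barrio et al. (2025) survey the area. Kato and Wang (2026) study minimax rates when the separation between the distributions vanishes. For the 1-Wasserstein distance, Liang (2019) shows that plugging in is optimal up to logarithms.

[^2]: Cattaneo and Jansson (2018) show that the bootstrap captures the bias caused by undersmoothing in semiparametric problems. Bootstrap iteration goes back to Hall and Martin (1988) and is applied to high-dimensional functionals by Koltchinskii and Zhilova (2021). The step sizes that make it exact for polynomials are due to Schäfer (2024). The resulting estimator is a U-statistic of the kind studied by Robins et al. (2008), and our truncation rule adapts their hyperbolic truncation. The lower bound matches moments as in Lepski, Nemirovski and Spokoiny (1999). The Monge–Ampère equation is linearized for statistical purposes by Manole et al. (2023).

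## 1 Plug-in estimation

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$. For a pair $\pi=(f,g)$ of densities on $\mathbb T$, the parameter of interest is

$$
\theta(\pi)=\min \mathbb E\,\operatorname{dist}(X,Y)^2,
$$

where the minimum is over all joint distributions with $X\sim f$ and $Y\sim g$. In the *one-sample problem*, $g$ is known and we observe independent draws $Z_i=X_i$ from $f$. In the *two-sample problem* we observe independent pairs $Z_i=(X_i,Y_i)$ with density $f(x)g(y)$. In both cases $i=1,\dots,n$.

Write $\mathcal F(s,M)$ for the set of densities with $f\ge1/M$ and Hölder norm $\|f\|_{C^s}\le M$. The norm is scaled so that the uniform density has norm one.

We use the following regularity theorem (Cordero-Erausquin 1999; see Manole et al. 2024 for the uniform constants). Let $t>0$ be a non-integer and let $f,g\in\mathcal F(t,M)$. Then there is a unique mean-zero function $u\in C^{2+t}(\mathbb T)$ such that $T(x)=x+\nabla u(x)$ has a positive-definite Jacobian $DT$ and

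$$
g(T)\det DT=f. \tag{1.1}
$$

Both $\|u\|_{C^{2+t}}$ and $\|DT^{-1}\|_\infty$ are bounded in terms of $(d,t,M)$.

Any $C^2$ solution of (1.1) with $DT>0$ gives the optimal map, so that $\theta(\pi)=\int|\nabla u|^2f$. The optimal dual potentials are

$$
\varphi=-2u,\qquad \psi(y)=\min_{x\in\mathbb R^d}\{|x-y|^2+2u(x)\}.
$$

By symmetry $\psi$ is as smooth as $\varphi$. The efficiency bound for $\theta$ is $\sigma^2=\operatorname{var}\varphi(X)$ in the one-sample problem and $\sigma^2=\operatorname{var}\varphi(X)+\operatorname{var}\psi(Y)$ in the two-sample problem (Manole et al. 2024). It is positive when $f\ne g$.

Let $S_K$ be the orthogonal projection on the trigonometric polynomials of degree at most $K$ in each variable. For a distribution $R$ of $Z$, let $S_KR$ be the pair of its projected marginals. In the one-sample problem its second component is $S_Kg$. With $\hat R$ the empirical distribution, the plug-in estimator is

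$$
\hat\theta=\theta(\hat\pi),\qquad \hat\pi=S_K\hat R .
$$

We set it to zero if $\hat\pi$ is not positive.

Around a pair of positive trigonometric polynomials, $\theta$ has a Taylor expansion

$$
\theta(\pi+h)=\theta(\pi)+\sum_{j\ge1}B_j[h,\dots,h]. \tag{1.2}
$$

Here $h=(h^f,h^g)$ is a small pair of mean-zero trigonometric polynomials and $B_j$ is a symmetric $j$-linear form (Lemma A.1).

The estimator $\hat\theta$ has two sources of bias. Dropping the frequencies above $K$ causes an error of order $K^{-2-2s}$. Noise in the roughly $K^d$ fitted coefficients enters through $B_2$ and causes a bias of order $K^{d-2}/n$. Both can be made $o(n^{-1/2})$ only when $s>(d-4)/2$. We will take $K$ large enough to remove the first and leave the second to the bootstrap.

## 2 Bootstrap inference

The first procedure is the parametric bootstrap. Draw $n$ observations from $\hat\pi$ and compute the plug-in estimator $\hat\theta^*$ from them, using the same $K$. Let $q^*_a$ be the $a$-th quantile of $\hat\theta^*-\hat\theta$ given the data. Theorem 1 shows that

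$$
[\hat\theta-q^*_{1-a/2},\ \hat\theta-q^*_{a/2}]
$$

has asymptotic coverage $1-a$ for suitable $K$ whenever $s>3(d-4)/8$. The bias of $\hat\theta$ may be much larger than its standard deviation.

Near $s_*(d)$ we need more Fourier coefficients than there are observations. The plug-in density is then not consistent. The second procedure therefore replaces $\theta$ by a polynomial, which can be evaluated at any distribution.

Set aside $\lceil n/\log n\rceil$ observations and use them to compute a pilot $\hat\pi_0$. This is the plug-in pair with cut-off $\underline K\asymp n^{1/(d+2s)}$. Let $B_j$ be the forms in (1.2) at $\hat\pi_0$. Split the frequencies into blocks,

$$
h_{\underline K}(R)=S_{\underline K}R-\hat\pi_0,\qquad h_K(R)=(S_K-S_{K/2})R\quad\text{for }K=2\underline K,4\underline K,\dots,\overline K .
$$

In the one-sample problem the second component of every block is set to zero. Call a tuple of blocks $(K_1,\dots,K_j)$ *admissible* if

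$$
\prod_{i=1}^j(K_i/\underline K)^{d+2s}\le\max_i K_i^d. \tag{2.1}
$$

We will see that these are the terms whose sampling noise is no larger than their worst-case size. For a fixed order $J$, put

$$
p(R)=\theta(\hat\pi_0)+\sum_KB_1[h_K(R)]+\sum_{j=2}^J\ \sum_{\text{admissible}}B_j[h_{K_1}(R),\dots,h_{K_j}(R)],
$$

where the last sum is over ordered tuples.

Now let $\hat R$ be the empirical distribution of the remaining $m$ observations, and let $\hat R^*$ be that of $m$ draws from $\hat R$. The plug-in value $p(\hat R)$ is severely biased. Starting from $p_1=p$, we repeatedly subtract the bias seen in the bootstrap world:

$$
p_j(\hat R)=p_{j-1}(\hat R)-\frac{\mathbb E^*p_{j-1}(\hat R^*)-p(\hat R)}{\lambda_j},\qquad \lambda_j=\prod_{l=1}^{j-1}\Big(1-\frac lm\Big), \tag{2.2}
$$

for $j=2,\dots,J$. Our estimator $\check\theta$ is $p_J(\hat R)$, truncated to $[0,d]$. It is set to zero if $\hat\pi_0$ is not positive.

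For inference, take a pair $\tilde\pi$ of smooth fitted densities, with $\tilde g=g$ in the one-sample problem. Draw $n$ observations from $\tilde\pi$ and compute $\check\theta^*$ from them. The quantiles of $\check\theta^*-\theta(\tilde\pi)$ give a confidence interval around $\check\theta$ in the same way as before.

## 3 Examples

**Uniform densities.** At $f=g=1$ the quadratic form is

$$
B_2[h,h]=\sum_{k\ne0}\frac{|c_k(h^f)-c_k(h^g)|^2}{4\pi^2|k|^2},
$$

where $c_k$ denotes the $k$-th Fourier coefficient. Each empirical coefficient has variance $1/n$. The bias contributed by $B_2$ in the two-sample problem is therefore

$$
\frac2n\sum_{0<|k|_\infty\le K}\frac1{4\pi^2|k|^2}\asymp \frac{K^{d-2}}{n} .
$$

As in a fixed-effect model, each fitted coefficient adds a bias of order $1/n$.

**Radial perturbations.** Let $\mu\ge0$ be a non-zero smooth function with compact support in $(0,1)$. Let $\omega(x)=\mu'(|x|^d)$ on the unit ball, whose volume we denote by $V_d$. Then $\omega$ integrates to zero.

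For small $|t|$, the optimal map from $1+t\omega$ to the constant $1$ is radial. It sends $z=|x|^d$ to $z+t\mu(z)$, and its cost is

$$
w(t)=V_d\int_0^1\big((z+t\mu)^{1/d}-z^{1/d}\big)^2(1+t\mu')\,dz .
$$

The function $z\mapsto\int_z^{z+t\mu(z)}(x^{1/d}-z^{1/d})^2dx$ vanishes near $0$ and $1$, so its derivative integrates to zero. This gives

$$
w(t)=\frac{2V_d}d\int_0^1z^{1/d-1}\int_z^{z+t\mu}(x^{1/d}-z^{1/d})\,dx\,dz=\sum_{j\ge2}w_jt^j,
$$

with

$$
w_j=\frac{2V_d}{dj}\binom{1/d}{j-1}\int_0^1z^{2/d-j}\mu^j\,dz\ \ne0\qquad\text{for every }j\ge2. \tag{3.1}
$$

This explains the exponents $\rho_j$. Place about $K^d$ such perturbations on disjoint balls of radius $1/K$, with amplitudes of order $K^{-s}$. The $j$-th moment of the amplitudes contributes $K^{-2-js}$ to $\theta$. The data are uninformative about this moment once $K^d(nK^{-d-2s})^j$ is small. At that point $K^{-2-js}\asymp n^{-\rho_j}$. The proof of Theorem 3 makes this argument precise.

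**Smoothness requirements.** Table 1 gives the value that $s$ must exceed for root-$n$ inference. The last column is also the lower bound for both problems.

| $d$ | Manole et al. (2024) | Parametric bootstrap | Iterated, two samples | Iterated, one sample |
|---|---|---|---|---|
| 5 | 0.5 | 0.375 | 0.151 | 0.028 |
| 6 | 1 | 0.75 | 0.281 | 0.100 |
| 8 | 2 | 1.5 | 0.500 | 0.333 |
| 10 | 3 | 2.25 | 0.686 | 0.667 |
| 11 | 3.5 | 2.625 | 0.833 | 0.833 |
| 12 | 4 | 3 | 1 | 1 |
| 20 | 8 | 6 | 3 | 3 |

*Table 1: Smoothness thresholds implied by Theorems 1, 3 and 4.*

The binding order is $j=2$ for $d\ge12$ and $j=3$ for $8\le d\le12$. For $d=5$, the orders nine and ten bind.

## 4 A note on computation

Neither procedure uses an expression for the bias. The first needs only a routine that solves transport problems.

The second needs the forms $B_j$, but only in the directions $h_K$. Substitute $\hat\pi_0+\sum_Kt_Kh_K$ into (1.1) and expand $u$ in powers of the $t_K$. Each coefficient solves a linear elliptic equation whose right-hand side involves lower-order coefficients only. The elliptic operator depends on the pilot alone, so it is the same for every term and every resample in (2.2).

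The nested expectations in (2.2) can be simulated along chains. Indeed, $p_J(\hat R)$ is a linear combination of the expectations of $p$ after $0,1,\dots,J-1$ successive resampling steps.

The order $J$ may be large. We treat bootstrap expectations and solutions of differential equations as exact, and make no claim about numerical cost or accuracy in small samples.

## 5 Asymptotic theory

**Assumption 1.** *We have $d\ge5$ and $f\in\mathcal F(s,M)$ for some $s>0$ and $M>1$. In the one-sample problem $g$ is a fixed, positive, infinitely differentiable density. In the two-sample problem $g\in\mathcal F(s,M)$.*

Let $\mathcal P$ be the set of pairs allowed by Assumption 1. For $\theta_0>0$, let $\mathcal P_0$ be the subset on which $\theta\ge\theta_0$.

The next assumption fixes the tuning of $\check\theta$.

**Assumption 2.** *Fix $0<\delta<s/(d+2s)$ and an integer $J\ge1/\delta$. The cut-offs are powers of two, with $\underline K\asymp n^{1/(d+2s)}$. In the one-sample problem $\overline K\asymp n$. In the two-sample problem $\overline K\asymp\underline K^{1+s}n^{-\delta}$.*

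The last assumption concerns the fitted model from which $\check\theta^*$ is drawn.

**Assumption 3.** *Uniformly over $\mathcal P$, we have $\|\tilde\pi-\pi\|_\infty\to0$ in probability and, for some $M'$, $\tilde\pi\in\mathcal F(s,M')^2$ with probability tending to one.*

Kernel estimators with a smooth, non-negative, compactly supported kernel and bandwidth $1/\log n$ satisfy Assumption 3.

We begin with the uncorrected plug-in estimator.

**Theorem 1.** *Let Assumption 1 hold with $f\ne g$. Let $K\asymp n^\kappa$, where $1/(4+4s)<\kappa<2/(3d-4)$. Then*

$$
\sup_a\Big|\mathbb P^*\big(\sqrt n(\hat\theta^*-\hat\theta)\le a\big)-\mathbb P\big(\sqrt n(\hat\theta-\theta)\le a\big)\Big|\to0
$$

*in probability, and the interval of Section 2 has asymptotic coverage equal to its nominal level.*

Such a $\kappa$ exists exactly when $s>3(d-4)/8$.

Our main results are the next three theorems. Let

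$$
\rho_\dagger=\frac{2(1+s)^2}{d+2s}.
$$

Put $\bar\rho=\rho$ in the one-sample problem and $\bar\rho=\min\{\rho,\ \rho_\dagger-2(1+s)\delta\}$ in the two-sample problem.

**Theorem 2.** *Let Assumptions 1 and 2 hold. For every $\varepsilon>0$,*

$$
\sup_{\pi\in\mathcal P}\mathbb E|\check\theta-\theta|=O\big(n^{-1/2}+n^{-\bar\rho+\varepsilon}\big).
$$

**Theorem 3.** *Consider the two-sample problem, or the one-sample problem with uniform $g$. There are $c,\theta_0>0$ such that, for all large $n$, every estimator $\theta_n$ satisfies*

$$
\sup_{\pi\in\mathcal P_0}\mathbb P\big(|\theta_n-\theta|\ge c\,n^{-r}\big)\ge1/4 .
$$

As $\delta$ can be arbitrarily small, these two theorems show that the minimax risk is $n^{-r+o(1)}$ in the one-sample problem with uniform $g$. The same holds in the two-sample problem whenever $\rho_\dagger\ge r$. This covers every $s\ge1$, because then $\rho_\dagger>\rho_2$. The exponent $r$ is strictly larger than the plug-in exponent $2(1+s)/(d+2s)$ whenever the latter is below $1/2$.

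**Theorem 4.** *Let Assumptions 1–3 hold with $\bar\rho>1/2$, and let $\theta_0>0$. Uniformly over $\mathcal P_0$, the distribution of $\sqrt n(\check\theta-\theta)/\sigma$ converges to the standard normal, and*

$$
\sup_a\Big|\mathbb P^*\big(\sqrt n(\check\theta^*-\theta(\tilde\pi))\le a\big)-\mathbb P\big(\sqrt n(\check\theta-\theta)\le a\big)\Big|\to0
$$

*in probability.*

In the one-sample problem, $\bar\rho>1/2$ means $s>s_*(d)$. In the two-sample problem, with $\delta$ small, we need in addition that $s>(\sqrt{4d-7}-3)/4$. This follows from $s>s_*(d)$ when $d\ge11$. By Theorem 3, no estimator is uniformly root-$n$ consistent when $s<s_*(d)$.

## Conclusion

Much of the bias of plug-in estimators of the Wasserstein distance is an incidental-parameter bias, and the bootstrap can remove it. What cannot be removed is described by the exponents $\rho_j$, one for each order in the expansion of the distance.

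Some cases are not settled here. In the two-sample problem our bounds do not match when $\rho_\dagger<r$, which can happen only for $s<1$. In particular, the exact root-$n$ threshold for two samples remains open for $5\le d\le10$. The difficulty is that high frequencies of $f$ and $g$ interact through the optimal map, and the pilot locates this map only up to $\underline K^{-1-s}$.

We have also not treated the boundary case $s=s_*(d)$, the $n^{o(1)}$ factor in the rate, adaptation to unknown $s$, or domains with a boundary. In the one-sample problem, the lower bound is proved for the uniform reference density only.

## Appendix

**Notation and standard facts.** We write $A\lesssim B$ if $A\le CB$ for a constant that does not depend on $n$, on the cut-offs, or on the densities in the class considered. We write $A\lessapprox B$ if $A\lesssim n^\varepsilon B$ for every $\varepsilon>0$. All cut-offs are bounded by a power of $n$.

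For a mean-zero function $h$, let $\mathsf Vh=\nabla\Delta^{-1}h$, so that $h=\operatorname{div}\mathsf Vh$. For $\alpha\in(0,1)$ define

$$
\|h\|_-=\|\mathsf Vh\|_{L^2},\qquad |h|=\|\mathsf Vh\|_\infty,\qquad \|h\|_K=\|h\|_{C^\alpha}+K\|\mathsf Vh\|_{C^\alpha}.
$$

The norm of a pair is the sum of the norms of its components.

By Bernstein's inequality for trigonometric polynomials of degree $K$, a partial derivative increases any translation-invariant norm by a factor of at most $2\pi K$. Hence, if $h$ has degree at most $K'$,

$$
\|h\|_-\le|h|,\qquad\|h\|_K\lesssim K'^{\,\alpha}\max\{K,K'\}\,|h|. \tag{A.1}
$$

The factor $K'^{\,\alpha}$ is absorbed into $\lessapprox$ by taking $\alpha$ small.

For $f\in\mathcal F(s,M)$ we have $\|f-S_Kf\|_\infty\lessapprox K^{-s}$, and $S_Kf$ is bounded in $C^t$ for each $t<s$. Since $\mathsf V(f-1)$ is bounded in $C^{1+t}$ for such $t$,

$$
|(S_K-S_{K/2})f|\lessapprox K^{-1-s}. \tag{A.2}
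$$

Summing Fourier coefficients gives, for a point mass $\delta_x$,

$$
\|S_K\delta_x-1\|_-^2\lesssim K^{d-2},\qquad|S_K\delta_x-1|\lesssim K^{d-1}. \tag{A.3}
$$

The supremum of a trigonometric polynomial of degree $K$ is at most twice its maximum over a grid of $O(K^d)$ points. Let $\hat R$ be based on at least $n/\log n$ draws from bounded densities $\pi$, and let $K^d\le n$. Then (A.3), Bernstein's tail bound and a union bound show that, with probability at least $1-1/n$,

$$
|S_K\hat R-S_K\pi|\lessapprox K^{d/2-1}n^{-1/2}. \tag{A.4}
$$

By duality, if $(\varphi,\psi)$ are the potentials at $(f,g)$, then for all densities $f',g'$,

$$
\theta(f',g')\ge\theta(f,g)+\int\varphi(f'-f)+\int\psi(g'-g). \tag{A.5}
$$

Apply this at both $\pi$ and $S_K\pi$, for $K$ large. The potentials are bounded in $C^{2+t}$ for non-integer $t<s$, and

$$
\Big|\int\varphi(f-S_Kf)\Big|\le\|\varphi-S_K\varphi\|_{L^2}\|f-S_Kf\|_{L^2}.
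$$

Therefore

$$
|\theta(S_K\pi)-\theta(\pi)|\lessapprox K^{-2-2s}. \tag{A.6}
$$

In the one-sample problem, (A.5) also shows that replacing $g$ by $S_Kg$ changes $\theta$ by $O(1/n)$ whenever $K$ is at least a positive power of $n$.

Finally, on $\mathcal F(t,M)^2$ the potentials are uniformly continuous functions of $\pi$, in supremum norm. This follows from compactness and the uniqueness of the solution to (1.1). Hence $\theta$ and $\sigma$ are uniformly continuous as well.

**Lemma A.1.** *Let $\pi_0=(f_0,g_0)\in\mathcal F(\alpha,M)^2$, where $g_0$ is a trigonometric polynomial of degree at most $K$. Consider any finite-dimensional space of pairs $h$ of mean-zero trigonometric polynomials in which $h^g$ has degree at most $K$. There are constants $c,C$, depending only on $(d,\alpha,M)$, such that $h\mapsto\theta(\pi_0+h)$ extends to a holomorphic function $\Theta$ on the complex ball $\|h\|_K<c$, with*

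$$
|\Theta(h)|\le C,\qquad|D^2\Theta(h)[h_1,h_2]|\le C\|h_1\|_-\|h_2\|_- .
$$

*Consequently, for each fixed $j\ge2$,*

$$
|B_j[h_1,\dots,h_j]|\lesssim\|h_1\|_-\|h_2\|_-\prod_{i=3}^j\|h_i\|_K. \tag{A.7}
$$

**Proof.** Let $T_0=\mathrm{id}+\nabla u_0$ be the optimal map at $\pi_0$. Let $\mathcal X$ be the space of complex mean-zero functions in $C^{2+\alpha}$, with norm

$$
\|v\|_{\mathcal X}=\|v\|_{C^{2+\alpha}}+K\|v\|_{C^{1+\alpha}}.
$$

Let $\mathcal Y$ be the space of complex mean-zero functions in $C^\alpha$, with norm $\|\cdot\|_K$. Put $T=T_0+\nabla v$ and $T_t=T_0+t\nabla v$.

Let $\gamma$ be a trigonometric polynomial of degree at most $K$, and let $\|v\|_{\mathcal X}\le1$. Expand

$$
\gamma(T)=\sum_\beta\partial^\beta\gamma(T_0)\frac{(\nabla v)^\beta}{\beta!}.
$$

The map $T_0$ is bi-Lipschitz and $\|\nabla v\|_{C^\alpha}\lesssim1/K$. Bernstein's inequality therefore gives

$$
\|\gamma(T)\|_{C^\alpha}\lesssim\|\gamma\|_{C^\alpha},\qquad\|\gamma(T)\|_{L^2}\lesssim\|\gamma\|_{L^2}. \tag{A.8}
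$$

Now take $\gamma=g_0+h^g$ and define

$$
\mathcal M(v,h^g)=\gamma(T)\det DT-f_0 .
$$

Write $\operatorname{adj}$ for the adjugate matrix. By Piola's identity $\operatorname{div}\operatorname{adj}DT=0$ we have, in the sense of distributions,

$$
\mathcal M(v,h^g)=\operatorname{div}\Big(\int_0^1\gamma(T_t)\operatorname{adj}DT_t\,dt\ \nabla v+\operatorname{adj}DT_0\,(\mathsf Vh^g)(T_0)\Big).
$$

Suppose that $\|v\|_{\mathcal X}\le1$ and $\|h^g\|_K\le1$. The definition of $\mathcal M$ and (A.8) give $\|\mathcal M\|_{C^\alpha}\lesssim1$. The last display and the boundedness of $\mathsf V\operatorname{div}$ on $C^\alpha$ give $\|\mathsf V\mathcal M\|_{C^\alpha}\lesssim1/K$. So $\mathcal M$ is a holomorphic map into $\mathcal Y$ that is bounded on the unit ball, uniformly in $K$. It satisfies $\mathcal M(0,0)=0$.

Its derivative in $v$ at the origin is

$$
L_0v=\operatorname{div}(A_0\nabla v)=\operatorname{tr}(A_0D^2v)+b\cdot\nabla v,
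$$

where

$$
A_0=g_0(T_0)\operatorname{adj}DT_0,\qquad b=\det DT_0\,\nabla g_0(T_0).
$$

The matrix $A_0$ is uniformly elliptic and bounded in $C^\alpha$, and $\|b\|_{C^\alpha}\lesssim K$.

As a map from $C^{2+\alpha}$ to $C^\alpha$, the operator $L_0$ is Fredholm of index zero. By its divergence form, its kernel consists of the constants and its range consists of mean-zero functions. So $L_0$ is a bijection from $\mathcal X$ to $\mathcal Y$.

The Schauder estimates in divergence and non-divergence form (Gilbarg and Trudinger 2001, Theorems 8.32 and 6.2) give

$$
\|v\|_{C^{1+\alpha}}\lesssim\|\mathsf VL_0v\|_{C^\alpha},\qquad\|v\|_{C^{2+\alpha}}\lesssim\|L_0v\|_{C^\alpha}+K\|v\|_{C^{1+\alpha}}.
$$

In the first estimate, the lower-order term has been removed by the energy and Poincaré inequalities. Hence $L_0^{-1}$ is bounded uniformly in $K$.

By Cauchy's estimates, the second derivatives of $\mathcal M$ are bounded on the ball of radius $1/2$. For $\|h\|_K<c$ with $c$ small, the map

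$$
v\mapsto v-L_0^{-1}\big(\mathcal M(v,h^g)-h^f\big)
$$

is therefore a contraction of a small ball in $\mathcal X$. Its fixed point $v(h)$ is holomorphic in $h$ and satisfies $\|v(h)\|_{\mathcal X}\lesssim\|h\|_K$.

For real $h$, the function $u=u_0+v(h)$ is real and solves (1.1) at $\pi_0+h$, with $DT>0$. Thus

$$
\Theta(h)=\int(\nabla u\cdot\nabla u)(f_0+h^f)
$$

is a bounded holomorphic extension of $\theta(\pi_0+h)$.

It remains to bound the second derivative. Put $\eta_i=h_i^f-h_i^g(T)\det DT$, and let $\dot u$ be the derivative of $u$ in the direction $h_2$. Differentiating (1.1) gives

$$
\operatorname{div}(A\nabla\dot u)=\eta_2,\qquad A=\gamma(T)\operatorname{adj}DT .
$$

At real $h$, (A.5) shows that $D\Theta[h_1]=\int\varphi h_1^f+\int\psi h_1^g$. The derivative of $\varphi$ in the direction $h_2$ is $-2\dot u$. By the envelope theorem, that of $\psi$ is $2\dot u\circ T^{-1}$. A change of variables gives

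$$
D^2\Theta(h)[h_1,h_2]=-2\int\dot u\,\eta_1 .
$$

Both sides are holomorphic in $h$, so this identity also holds for complex $h$.

By Piola's identity, $\eta_i=\operatorname{div}F_i$ with

$$
F_i=\mathsf Vh_i^f-\operatorname{adj}DT\,(\mathsf Vh_i^g)(T).
$$

By (A.8), $\|F_i\|_{L^2}\lesssim\|h_i\|_-$. For small $c$, the matrix $A$ is uniformly close to $A_0$. Testing the equation for $\dot u$ against the complex conjugate of $\dot u$ then gives $\|\nabla\dot u\|_{L^2}\lesssim\|F_2\|_{L^2}$. This proves the bound on $D^2\Theta$.

Cauchy's estimates for $h\mapsto D^2\Theta(h)[h_1,h_2]$ give (A.7). ∎

The forms $B_j$ are derivatives of $\theta$ in real directions. They therefore do not depend on the values of $K$ and $\alpha$ with which the lemma is applied.

**Proof of Theorem 1.** Let $\nu=(K^d/n)^{1/2}$. The conditions on $\kappa$ imply that $\nu$ is bounded by a negative power of $n$. They also imply that, for some $c>0$,

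$$
K^{-2-2s}+K^{-2}\nu^3+K^{-2-s}\nu^2\lesssim n^{-1/2-c}. \tag{A.9}
$$

For the last term, use $K^{-2-s}\nu^2=(K^{-2}\nu^3)^{2/3}(K^{-2-3s})^{1/3}$.

Following Higgins and Jochmans (2022), who use a device of Andrews (2005), we first derive an expansion that is uniform over a set of distributions. Fix a small $\alpha_0>0$ and a large $M'$. Let the data be drawn from any pair $\pi'$ that is bounded by $M'$ and has $S_K\pi'\in\mathcal F(\alpha_0,M')^2$. Expand around $S_K\pi'$.

Put $\zeta_i=S_K\delta_{Z_i}-S_K\pi'$, and let $\bar\zeta$ be the sample mean of the $\zeta_i$. By (A.1) and (A.4), with probability tending to one, $\|\bar\zeta\|_-\lessapprox\nu/K$ and $\|\bar\zeta\|_K\lessapprox\nu$. By Lemma A.1, the error of the second-order expansion of $\hat\theta$ is then $\lessapprox K^{-2}\nu^3$.

Write

$$
B_2[\bar\zeta,\bar\zeta]=n^{-2}\sum_{i,l}B_2[\zeta_i,\zeta_l].
$$

Given $\zeta_2$, the map $h\mapsto B_2[h,\zeta_2]$ is integration against a pair of mean-zero functions whose gradients have $L^2$ norm $\lesssim\|\zeta_2\|_-$. By Poincaré's inequality and (A.3), $\mathbb EB_2[\zeta_1,\zeta_2]^2\lesssim K^{d-2}$. So the off-diagonal terms have total standard deviation $\lesssim K^{d/2-1}/n$. The diagonal terms have total standard deviation $\lesssim K^{d-2}n^{-3/2}$. Both are $o(n^{-1/2})$.

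Hence, uniformly in $\pi'$,

$$
\hat\theta-\theta(S_K\pi')=B_1[\bar\zeta]+\beta(\pi')+o_P(n^{-1/2}),\qquad\beta(\pi')=\frac1n\mathbb E_{\pi'}B_2[\zeta_1,\zeta_1].
$$

This applies to $\pi'=\pi$, where $\theta(S_K\pi)=\theta+o(n^{-1/2})$ by (A.6). With probability tending to one it also applies to $\pi'=\hat\pi$, where $\theta(S_K\hat\pi)=\hat\theta$.

In both cases $B_1[\bar\zeta]$ is a centered sample mean of the projected potentials, and these converge uniformly to $\varphi$ and $\psi$. By the Berry–Esseen theorem, the distribution of $\sqrt nB_1[\bar\zeta]$ converges to $N(0,\sigma^2)$ in both cases.

It remains to compare the two biases. Passing from $\pi$ to $\hat\pi$ has three effects:

- The form $B_2$ changes by $\lessapprox\nu$ in its norm with respect to $\|\cdot\|_-$, by Lemma A.1 and Cauchy's estimates.
- The sampling densities change by $\lessapprox\nu+K^{-s}$ in supremum norm.
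- The centering of $\zeta_1$ changes by $\lessapprox\nu/K$ in $\|\cdot\|_-$.

With (A.3) and (A.9), these give

$$
|\beta(\hat\pi)-\beta(\pi)|\lessapprox K^{-2}\nu^2(\nu+K^{-s}),
$$

which is $o(n^{-1/2})$. Both distributions in the theorem are therefore within $o_P(1)$ of $N(\sqrt n\beta(\pi),\sigma^2)$ in Kolmogorov distance. The coverage statement follows because $\sigma>0$. ∎

**Proof of Theorem 2.** By (A.4) there is an event of probability at least $1-1/n$ on which $\hat\pi_0\in\mathcal F(\alpha_0,M')^2$, for fixed $\alpha_0$ and $M'$, and $\|\hat\pi_0-\pi\|_\infty=o(1)$. On the same event, by (A.2) and (A.4),

$$
|h_K(R_0)|\lessapprox K^{-1-s}\qquad\text{for all blocks }K, \tag{A.10}
$$

where $R_0$ is the true distribution of $Z$. The complement of this event contributes $O(1/n)$ to the risk. We condition on a pilot in this event.

*Step 1: the bootstrap removes the bias of $p$.* Call $q$ a polynomial of degree at most $j$ if $q(R)=\int k\,dR^{\otimes j}$ for a bounded function $k$. Let $\mathsf Tq(R)$ be the expectation of $q$ at the empirical distribution of $m$ draws from $R$.

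Separating tuples of distinct indices from tuples with ties shows that $\mathsf Tq-\lambda_jq$ has degree at most $j-1$. If $q$ has degree at most one, then $\mathsf Tq=q$.

The recursion (2.2) reads $p_j=p_{j-1}-(\mathsf Tp_{j-1}-p)/\lambda_j$. Hence

$$
\mathsf Tp_J-p=(\mathsf T-I)\prod_{j=2}^J(I-\mathsf T/\lambda_j)\,p=0,
$$

because the factors commute and, applied from $j=J$ downward, each lowers the degree by one.

So $p_J(\hat R)$ is symmetric in the observations and unbiased for $p(R)$ under every $R$. Such an estimator is unique (Halmos 1946). It therefore equals the U-statistic in which each term of $p$ is replaced by the average of

$$
B_j[h_{K_1}(\delta_{Z_{i_1}}),\dots,h_{K_j}(\delta_{Z_{i_j}})]
$$

over distinct indices $i_1,\dots,i_j$.

*Step 2: the omitted terms.* Let $h=\sum_Kh_K(R_0)$. By (A.6),

$$
|\theta(\hat\pi_0+h)-\theta|\lessapprox\overline K^{-2-2s}+n^{-1}.
$$

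Apply Lemma A.1 with $K=\underline K$ in the one-sample problem and with $K=\overline K$ in the two-sample problem. In both cases (A.1) and (A.10) give $\|h\|_K\lessapprox n^{-\delta}$. The remainder after order $J$ in (1.2) is therefore $\lessapprox n^{-\delta(J+1)}\le n^{-1}$.

Now fix $2\le j\le J$ and a tuple, ordered so that $K_1\ge\dots\ge K_j$. Put $\Lambda_i=K_i$ in the one-sample problem and $\Lambda_i=K_1$ in the two-sample problem. Use (A.7) with $K=\underline K$ and $K=K_1$, respectively, together with (A.1) and the symmetry of $B_j$. For any two positions $a\ne a'$ and any $h_i$ in block $K_i$, this gives

$$
|B_j[h_1,\dots,h_j]|\lessapprox\|h_a\|_-\,|h_{a'}|\prod_{i\ne a,a'}\Lambda_i|h_i|. \tag{A.11}
$$

Let $x_i=K_i/\underline K\ge1$ and define

$$
\mathsf b=\prod_{i=1}^jK_i^{-1-s}\prod_{i=3}^j\Lambda_i,\qquad\mathsf v=\mathsf b\,\underline K^{-d/2}x_1^s\prod_{i=2}^jx_i^{s+d/2}.
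$$

Condition (2.1) says exactly that $\mathsf v\le\mathsf b$. By (A.10) and (A.11), an omitted term is $\lessapprox\mathsf b=\min\{\mathsf b,\mathsf v\}$.

*Step 3: the noise in the retained terms.* Write $h_K(\delta_Z)=h_K(R_0)+\xi_K(Z)$. Expanding all arguments, the centered U-statistic of a tuple becomes a sum of degenerate U-statistics $U_I$. Here $I$ is the non-empty set of positions that carry $\xi$ instead of $h(R_0)$. By degeneracy,

$$
\mathbb EU_I^2\lesssim n^{-|I|}\,\mathbb EB_j[\cdots]^2,
$$

where on the right the positions in $I$ carry independent random vectors $\xi_{K_i}$.

By multilinearity, this last expectation depends on those vectors only through their covariance matrices. Let $a=\min I$. For $i\in I\setminus\{a\}$, we may thus replace $\xi_{K_i}$ by independent centered Gaussian vectors $G_i$ with the same covariances.

At each point, $\mathsf VG_i$ has variance $\lesssim K_i^{d-2}$, by (A.3) and the boundedness of the densities. The grid bound and the Gaussian maximal inequality then give

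$$
n^{-1/2}\big(\mathbb E|G_i|^2\big)^{1/2}\lessapprox K_i^{d/2-1}n^{-1/2}\asymp K_i^{-1-s}x_i^{s+d/2}. \tag{A.12}
$$

Given the $G_i$, the form is a linear functional $\ell$ of its $a$-th argument. Suppose that $|\ell(h)|\le\Gamma\|h\|_-$ on block $K_a$. Then $\ell$ is integration against a pair of functions in that block whose gradients have $L^2$ norm $\lesssim\Gamma$. So

$$
\mathbb E\,\ell(\xi_{K_a})^2\lesssim\begin{cases}\Gamma^2K_a^{-2}&\text{if }K_a>\underline K,\\ \Gamma^2&\text{if }K_a=\underline K.\end{cases}
$$

We bound $\Gamma$ by (A.11), taking $a'=2$ if $a=1$ and $a'=1$ otherwise.

Suppose first that $K_a>\underline K$. Then $n^{-1/2}K_a^{-1}\asymp K_a^{-1-s}x_a^s\underline K^{-d/2}$. The product of the $\Lambda_i$ in (A.11) equals $\prod_{i\ge3}\Lambda_i$ if $a\le2$, and is at most $x_2\prod_{i\ge3}\Lambda_i$ if $a\ge3$. With (A.10) and (A.12) we find

$$
(\mathbb EU_I^2)^{1/2}\lessapprox\mathsf b\,\underline K^{-d/2}\,x_a^s\,x_2^{1\{a\ge3\}}\prod_{i\in I\setminus\{a\}}x_i^{s+d/2}\ \le\ \mathsf v .
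$$

The last inequality uses $x_a\le x_1$, and the fact that $2\notin I$ when $a\ge3$. For a retained term, $\mathsf v=\min\{\mathsf b,\mathsf v\}$.

Suppose next that $K_a=\underline K$. Then $x_i=1$ for all $i\in I$. Since $\Lambda_iK_i^{-1-s}\le1$ for all $i$,

$$
(\mathbb EU_I^2)^{1/2}\lessapprox n^{-1/2}\underline K^{-1-s}.
$$

*Step 4: a bound on $\min\{\mathsf b,\mathsf v\}$.* Let

$$
\rho'=\min\Big\{\rho,\ \frac12+\frac{1+s}{d+2s}\Big\}.
$$

We show that $\min\{\mathsf b,\mathsf v\}\lesssim n^{-\rho'}$ in the one-sample problem, and that $\min\{\mathsf b,\mathsf v\}\lesssim n^{-\min\{\rho',\rho_\dagger\}}$ in the two-sample problem.

Write $x_i=\underline K^{y_i}$, so that $y_1\ge\dots\ge y_j\ge0$. In the one-sample problem, $\mathsf b=\underline K^{-G}$ and $\mathsf v=\underline K^{-(G+d/2-H)}$, where

$$
G=2+js+(1+s)(y_1+y_2)+s\sum_{i\ge3}y_i,\qquad H=sy_1+(s+d/2)\sum_{i\ge2}y_i .
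$$

We need $\max\{G,\,G+d/2-H\}\ge(d+2s)\rho'$.

Since $G$ increases along rays from the origin, it suffices to consider the simplex on which $H\le d/2$. There the maximum is the affine function $G+d/2-H$, so it suffices to check the vertices.

At the origin the value is at least $d/2+2+2s$, which exceeds $(d+2s)\rho'$. The other vertices are indexed by $l=1,\dots,j$. Their first $l$ coordinates equal

$$
\tau_l=\frac d{2ls+(l-1)d}
$$

and the remaining ones are zero. At these vertices $H=d/2$. For $l\ge2$,

$$
G\ge(2+ls)(1+\tau_l)=(d+2s)\rho_l .
$$

For $l=1$, we have $G\ge2+2s+(1+s)\tau_1\ge(d+2s)\rho_2$, because $\tau_1\ge2\tau_2$. This settles the one-sample problem.

In the two-sample problem we have $y_1\le s$, and $G$ is replaced by

$$
G'=2+2s+(1+s)\sum_{i=1}^jy_i+(j-2)(s-y_1).
$$

Note that $G'=G$ if $j=2$ or if all coordinates are equal.

Both $G'$ and $H$ depend only on $y_1$, on $\sum_iy_i$ and on $j$, and $G'$ is non-decreasing in $j$. We may therefore replace $y$ by the shortest vector of length at least two that has the same first coordinate and the same sum. This vector has the form $(y_1,\dots,y_1,t)$ with $0\le t\le y_1\le s$.

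If its length is two, the one-sample bound applies. Otherwise, $\max\{G',G'+d/2-H\}$ is a maximum of two affine functions of $(y_1,t)$ on a triangle, and so attains its minimum on an edge. There are three edges:

- On $t=y_1$, the one-sample bound applies.
- On $t=0$, it applies after deleting the last coordinate, which leaves $H$ unchanged and does not increase $G'$.
- On $y_1=s$, we have $G'\ge2(1+s)^2=(d+2s)\rho_\dagger$.

This settles the two-sample problem.

*Step 5: conclusion.* There are $O((\log n)^J)$ tuples. Let $\hat\varphi$ and $\hat\psi$ be the potentials at $\hat\pi_0$. Put $\chi(Z)=S_{\overline K}\hat\varphi(X)+S_{\overline K}\hat\psi(Y)$, omitting the second term in the one-sample problem. Steps 1 to 4 give

$$
\mathbb E\Big|p_J(\hat R)-\theta-\frac1m\sum_i\big(\chi(Z_i)-\mathbb E\chi(Z)\big)\Big|\lessapprox n^{-\bar\rho}+n^{-1/2}\underline K^{-1-s}+n^{-1}, \tag{A.13}
$$

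where the sum runs over the $m$ observations not used for the pilot. The function $\chi$ is bounded, so the sample mean has standard deviation $O(n^{-1/2})$. Truncation to $[0,d]$ cannot increase the error. ∎

**Proof of Theorem 3.** Take $g=1$. A sample from $g$ then carries no information, so it is enough to treat the one-sample problem. Extend the function $\omega$ of Section 3 by zero outside the unit ball.

Fix a ball of radius $1/8$ with center $x_0$. For large $K$, choose $N\asymp K^d$ balls of radius $1/K$, with centers $x_k$, that are disjoint from each other and from the fixed ball. For $\xi\in[0,1]^N$ let

$$
f_\xi(x)=1+t_0\,\omega\big(8(x-x_0)\big)+\tau\sum_{k=1}^N\xi_k\,\omega\big(K(x-x_k)\big),\qquad\tau=c_0K^{-s}.
$$

For small $t_0,c_0>0$ these densities lie in $\mathcal F(s,M)$. The radial maps of Section 3 combine into a solution of (1.1) with $DT>0$. Hence

$$
\theta(f_\xi,1)=8^{-d-2}w(t_0)+K^{-d-2}\sum_{k=1}^Nw(\tau\xi_k).
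$$

Take $\theta_0=8^{-d-2}w(t_0)>0$.

Suppose first that $r=1/2$. Set $\xi=0$ and compare $t_0$ with $t_0+c_0n^{-1/2}$. The Kullback–Leibler divergence between the two samples is $O(c_0^2)$. The two values of $\theta$ differ by order $n^{-1/2}$, because $w'(t_0)>0$. Le Cam's two-point bound gives the claim.

Now suppose that $r=\rho_j<1/2$ for some $j\ge2$. This implies $d>2js$. Choose

$$
K\asymp n^{j/((j-1)d+2js)},
$$

so that $K^d\gtrsim n$ and $K^{-2-js}\asymp n^{-\rho_j}$.

Let $\varpi_0$ put mass $2^{1-j}\binom jl$ on the points $l/j$ with $l$ even and $0\le l\le j$. Let $\varpi_1$ do the same for $l$ odd. These two distributions have the same moments of order below $j$ and different moments of order $j$. Draw the $\xi_k$ independently from $\varpi_0$, or independently from $\varpi_1$.

By (3.1), the means of $\theta$ under the two priors differ by an amount

$$
\Delta_n\asymp K^{-2}\tau^j\asymp n^{-\rho_j}.
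$$

Under either prior, the standard deviation of $\theta$ is $O(K^{-2-d/2}\tau^2)$. This is $o(\Delta_n)$, because $d>2js$.

The probability of each ball does not depend on $\xi$. Condition on the ball, if any, in which each observation falls. Observations in different small balls are then independent, and those outside the small balls have the same distribution under both priors.

Consider a small ball that holds $N_k$ observations, rescaled to the unit ball. Relative to the uniform distribution, their joint density under prior $i$ is

$$
q_i=\sum_{A\subset\{1,\dots,N_k\}}\tau^{|A|}\,\mathbb E_{\varpi_i}\big(\xi^{|A|}\big)\prod_{a\in A}\omega(x_a).
$$

The products in this sum are orthogonal, and $q_0\ge2^{-N_k}$ for large $K$. The $\chi^2$-divergence of $q_1$ from $q_0$ is therefore at most

$$
2^{N_k}\sum_{l\ge j}\binom{N_k}l(C\tau^2)^l .
$$

Here $N_k$ is binomial with parameters $n$ and $\varrho\asymp K^{-d}$, and $n\varrho\lesssim1$. So

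$$
\mathbb E\,2^{N_k}\binom{N_k}l\le e^{n\varrho}\frac{(2n\varrho)^l}{l!}.
$$

The Kullback–Leibler divergence is bounded by the $\chi^2$-divergence and is additive over the balls. Between the two mixtures it is thus

$$
\lesssim K^d(nK^{-d}\tau^2)^j\asymp c_0^{2j}.
$$

For small $c_0$, Pinsker's inequality bounds their total variation distance by $1/8$.

Under each prior, $\theta$ lies within $\Delta_n/4$ of its mean with probability tending to one. An estimator with error below $\Delta_n/4$ would then identify the prior. Under one of the two priors, the probability of an error of at least $\Delta_n/4$ is therefore at least $7/16-o(1)$. ∎

**Proof of Theorem 4.** When $\bar\rho>1/2$, the right-hand side of (A.13) is $o(n^{-1/2})$, uniformly over $\mathcal P$.

The pilot is uniformly consistent and its potentials are bounded in $C^2$. By continuity of the potentials, $S_{\overline K}\hat\varphi\to\varphi$ and $S_{\overline K}\hat\psi\to\psi$ in supremum norm. On the compact set $\mathcal P_0$, the function $\sigma$ is continuous and positive, and so bounded away from zero. Also, $m/n\to1$. Since $\theta_0\le\theta\le d/4$, the truncation is inactive with probability tending to one. The Berry–Esseen theorem now gives the first claim, uniformly over $\mathcal P_0$.

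The estimator does not depend on $M$ or $\theta_0$. The first claim therefore also holds with $M'$ and $\theta_0/2$ in their place. By Assumption 3 and the continuity of $\theta$, the pair $\tilde\pi$ lies in this larger class with probability tending to one.

The bootstrap distribution of $\sqrt n(\check\theta^*-\theta(\tilde\pi))$ is thus within $o_P(1)$ of $N(0,\sigma^2(\tilde\pi))$ in Kolmogorov distance. Finally, $\sigma(\tilde\pi)-\sigma(\pi)\to0$ in probability, uniformly over $\mathcal P_0$. ∎
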